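# Mating Siegel quadratic polynomials beyond the Petersen–Zakeri condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yampolsky and Zakeri proved that two Siegel quadratic polynomials with non-opposite rotation numbers of bounded type are conformally mateable. We prove this for a class of rotation numbers that contains all those with $\log a_n=O(n\log n)$, and also some Liouville numbers. We also prove that the quadratic Julia sets in this class are locally connected.

## 1. Introduction

For an irrational $\theta=[a_1,a_2,\dots]\in(0,1)$, let $P_\theta(z)=e^{2\pi i\theta}z+z^2$. If its Julia set is locally connected, let $\gamma_\theta(t)$ be the landing point of the external ray of angle $t$. Glue the filled Julia sets of $P_\theta$ and $P_\nu$ by $\gamma_\theta(t)\sim\gamma_\nu(-t)$. A rational map is a *conformal mating* of $P_\theta$ and $P_\nu$ if it is conjugate to the induced map of this quotient by a homeomorphism that is conformal on the interiors of the filled Julia sets. Milnor [Mi] asked whether the mating exists whenever both Julia sets are locally connected and $\theta+\nu\notin\mathbb Z$.

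### Previous results

* Yampolsky and Zakeri [YZ] proved this for $\theta,\nu$ of bounded type.
* A bounded type Siegel quadratic can also be mated with $P_\nu$ for rational $\nu$ (Fu–Yang [FY]) and with postcritically finite quadratics (Fu–Zhang [FZ]).
* Petersen and Zakeri [PZ] proved that $J(P_\theta)$ is locally connected under the full-measure condition
$$\log a_n=O(\sqrt n).\tag{PZ}$$
Shen [Sh] relaxed this condition by logarithmic factors.
* According to [FY, §1.2], which refers to 2011 slides of Chéritat, G. Zhang answered Milnor's question for "typical" $\theta,\nu$. I understand this to mean (PZ), as in [Z2]. I know of no written proof, but I regard that case as known.

Dudko, Lyubich, Luo and Lim [DLy, DLu, DLi] have obtained a priori bounds for all rotation numbers, and [DLu] describes the postcritical sets of the rational maps considered here. To my knowledge these papers do not construct matings.

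### New results

Put $b_n(\theta)=1+\max_{j\le n}\log a_j$. Let $\mathcal A$ be the set of irrationals $\theta\in(0,1)$ such that
$$\sum_n\frac1{b_n(\theta)}=\infty\qquad\text{and}\qquad \log b_n(\theta)=o(n).$$

**Theorem A.** If $\theta\in\mathcal A$, then $J(P_\theta)$ is locally connected, and $P_\theta$ has a Siegel disk bounded by a Jordan curve through the critical point.

**Theorem B.** Let $\theta,\nu\in\mathcal A$ with $\theta+\nu\ne1$. Then
$$F_{\theta,\nu}(z)=z\,\frac{z+e^{2\pi i\theta}}{1+e^{2\pi i\nu}z}$$
is a conformal mating of $P_\theta$ and $P_\nu$, and it is the only one up to Möbius conjugacy. Its Julia set is locally connected. Its two Siegel disks are Jordan domains with disjoint closures, each with a critical point on its boundary.

The class $\mathcal A$ contains every $\theta$ with $\log a_n=O(n\log n)$, so the allowed growth is more than the square of that in (PZ).

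Numbers satisfying (PZ) are Diophantine of every exponent greater than 2, whereas $\mathcal A$ contains Liouville numbers. For example, let $n_1=2$ and $n_{i+1}=n_i^3$, take $a_{n_i}=\lceil e^{n_i^2}\rceil$, and let all other $a_n$ be $1$. On the other hand, $\mathcal A$ does not contain all Diophantine numbers, and I do not settle Milnor's question in full.

### Method

The David surgery of [PZ] uses the maximal dilatation at level $n$, which has order $(\log a_n)^2$. We use the *mean* dilatation, which has order $\log a_n$ on suitable dynamically defined disks. The main point is that an orbit approaching a Siegel boundary supplies one such disk for each level. This gives annuli of total modulus comparable to $\sum 1/b_n$.

Several ideas are borrowed:

* Nearly backward invariant neighborhoods of the circle, combined with a covering lemma, come from Zhang [Z1].
* Approximation by bounded type is used as in [Z2].
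* As I recall, a model with two invariant circles also underlies Zhang's announcement. I construct one from scratch, but do not claim the idea.
* Section 8 adapts the pullback argument of Rees and Shishikura [Shi].

## 2. The models

Let $\Sigma=\mathbb C/\mathbb Z\cup\{\pm i\infty\}$, a Riemann sphere, and let $\pi:\mathbb C\to\mathbb C/\mathbb Z$ be the projection. For $h>0$ let $S=\{0<\operatorname{Im}w<h\}$, with boundary lines $L_0=\mathbb R$ and $L_1=\mathbb R+ih$. Put $A=\pi(S)$ and $\mathbb T_i=\pi(L_i)$. The *cap* $D_i$ is the component of $\Sigma\setminus\overline A$ bounded by $\mathbb T_i$.

Lengths and areas are flat unless stated otherwise. We identify $\mathbb Z$-invariant subsets of $S$ with subsets of $A$.

### 2.1. The two-circle model

**Proposition 2.1.** Let $\alpha_0<\alpha_1<\alpha_0+1$. There are $h>0$ and a holomorphic map $G$ from a neighborhood of $\overline A$ to $\Sigma$ with these properties:

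1. $G$ restricts to an orientation-preserving homeomorphism $g_i$ of $\mathbb T_i$, with rotation number $\alpha_i$ in the coordinate $\operatorname{Re}w$.
2. The only critical points of $G$ in $\overline A$ are one point $c_0\in\mathbb T_0$ and one point $c_1\in\mathbb T_1$, both of local degree 3.

*Proof.* Set
$$p(w)=\frac1{2h}\sum_{j\in\mathbb Z}\operatorname{sech}\frac{\pi(w+j)}h .$$
This function is even, 1-periodic and positive on $\mathbb R$, and $p(w+ih)=-p(w)$. Its Fourier coefficients on $\mathbb R$ are $1/(2\cosh\pi nh)$. Its poles are simple, lie at $ih/2+\mathbb Z+ih\mathbb Z$, and have residues $\pm1/(2\pi i)$.

For $0<s<1$ and $t\in\mathbb R$ put
$$\Psi(w)=\int_w^{w+s}p,\qquad G(w)=w+t-\Psi(w).$$
Because of the residues, $G$ is a well-defined holomorphic map $\mathbb C/\mathbb Z\to\Sigma$, locally injective at the poles of $\Psi'$. For real $x$ we have $0<\Psi(x)<1/2$ and
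$$G(x)=x+t-\Psi(x),\qquad G(x+ih)=x+t+\Psi(x)+ih .$$
Since $\Psi'(-s-x)=-\Psi'(x)$, the range of $\Psi'$ on $\mathbb R$ is an interval $[-m,m]$, where $m=m(s,h)>0$.

The function $m$ is strictly decreasing in $h$. Indeed, let $h'>h$, and take the bounded harmonic function on $|\operatorname{Im}w|<h'/2$ with boundary values $\Psi_h'(\operatorname{Re}w)$ on both lines. By the Fourier coefficients, its restriction to $\operatorname{Im}w=h/2$ is $\Psi'_{h'}(\operatorname{Re}w)$. Now apply the strong maximum principle.

The defining series shows that $m\to\infty$ as $h\to0$. The Fourier series shows that $m\to0$ as $h\to\infty$. So $m(s,h)=1$ defines a continuous function $h=h(s)$, which we now use.

Both circle maps are then homeomorphisms, and $G'$ has a zero of even order on each circle. But $G'$ is an elliptic function of order four for the lattice $\mathbb Z+2ih\mathbb Z$. This proves (2).

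Let $\tau_0(s,t)$ and $\tau_1(s,t)$ be the translation numbers of $x+t-\Psi(x)$ and $x+t+\Psi(x)$. They are continuous, and
$$|\tau_0-t|\le\tfrac12,\qquad 2\min\Psi\le\tau_1-\tau_0\le2\max\Psi .$$
The function $\Psi$ is 1-Lipschitz, takes values in $(0,1/2)$ and has mean $s/2$. Thus $\tau_1-\tau_0$ tends to $0$ as $s\to0$ and to $1$ as $s\to1$, uniformly in $t$. The Poincaré–Miranda theorem on $[\epsilon,1-\epsilon]\times[\alpha_0-1,\alpha_0+1]$ gives a point where $\tau_1-\tau_0=\alpha_1-\alpha_0$ and $\tau_0=\alpha_0$. ∎

The same $\epsilon$ works for all nearby $(\alpha_0,\alpha_1)$. Given $\theta+\nu\neq1$, we take $\alpha_0=-\theta$ and $\alpha_1\equiv\nu\pmod 1$. In this model both caps are called *rotation caps*.

### 2.2. The polynomial model

In the coordinate $z=e^{-2\pi iw}$, let $G$ be the Blaschke product
$$e^{2\pi it}z^2\frac{z-3}{1-3z},$$
with $t$ chosen so that its rotation number on $|z|=1$ is $\theta$; see [YZ, §3]. Its critical points in $|z|\ge1$ are $c_0=\{z=1\}$, of local degree 3, and $\infty$, of local degree 2. Choose $h$ so large that $G(\overline D_1)\subset D_1$. Here only $D_0$ is a rotation cap, and $\alpha_0=-\theta$.

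Sections 2.3–7 treat both models together.

### 2.3. Filling the rotation caps

By Yoccoz's theorem, an analytic critical circle map with irrational rotation number is topologically conjugate to a rotation. By the Herman–Świątek theorem, the conjugacy is quasisymmetric when the rotation number has bounded type. Both are stated in [YZ, §2.3].

Let $\xi:\mathbb R\to\mathbb R$ be an increasing lift of the conjugacy from $s\mapsto s+\alpha_0$ to $g_0$, with $\pi\xi(0)=c_0$. Its Beurling–Ahlfors extension is
$$\Xi(s+it)=\frac{u_++u_-}2+i\,\frac{u_+-u_-}2,\qquad u_\pm=\int_0^1\xi(s\pm yt)\,dy .$$
It is a homeomorphism commuting with translation by 1, and a $C^1$ diffeomorphism off $\mathbb R$. It is quasiconformal if $\xi$ is quasisymmetric [Ah, Ch. IV]. Differentiating gives
$$|D\Xi(s+it)|\le C\,|\xi(s+t)-\xi(s-t)|/|t|.\tag{2.1}$$

Replace $G$ on $D_0$ by $w\mapsto\Xi(\Xi^{-1}(w)+\alpha_0)$. Do the same on $D_1$ if it is a rotation cap. Call the resulting map $\widetilde G:\Sigma\to\Sigma$.

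At a critical point on an invariant circle, the $A$-side is mapped with total angle $3\pi$ and the cap side with angle $\pi$. So $\widetilde G$ is a branched covering with exactly two simple critical points. By Riemann–Hurwitz it has degree two.

Define a function $K\ge1$ on $\Sigma$ as follows. On a rotation cap, $K$ is the dilatation of $\Xi^{-1}$. If an orbit enters an open rotation cap, $K$ takes its value at the point of first entry. Elsewhere $K=1$.

### 2.4. The inverse map on the strip

Let $\iota$ be the deck involution of $\widetilde G$. The closed caps are forward invariant, and $A$ separates the two critical values. Hence $\widetilde G^{-1}(A)$ is an essential subannulus of $A$ that covers $A$ twice. Lifting the inverse gives a univalent map $\varphi:S\to S$ with
$$\widetilde G\pi\varphi=\pi,\qquad \pi\varphi(w+1)=\iota\pi\varphi(w),\qquad\varphi(w+2)=\varphi(w)+1.\tag{2.2}$$
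It extends continuously to $\overline S$, because the boundary cluster sets of $\pi\varphi$ are connected and finite. By periodicity $\varphi(w)-w/2$ is bounded, so
$$|\varphi^n(w)-2^{-n}w|\le C\qquad(w\in\overline S,\ n\ge0).\tag{2.3}$$
The inverse branches of the iterates form the family
$$\mathcal F=\{w\mapsto\varphi^n(w+j):n\ge0,\ j\in\mathbb Z\}.$$

Write $g=g_0$, $c=c_0$ and $v=g(c)$. Put $U=\iota(D_0)$ and $\chi=(G|_{\overline U})^{-1}$. Then $U$ is a Jordan domain in $A$ with $\overline U\cap\partial A=\{c\}$. Fix a lift of $U$ to $S$. The sets $f(U)$, $f\in\mathcal F$, are pairwise disjoint. Their union consists of the points of $A$ that eventually enter $D_0$.

In a real-symmetric conformal coordinate at $c$, the map $G-v$ is the cube map and $U$ is the sector $\pi/3<\arg<2\pi/3$. This normal form, and compactness away from $c$, give the following.

* **(G1)** On $\overline U$ we have $\operatorname{dist}(\zeta,\partial A)\asymp|\zeta-c|$.
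* **(G2)** If $\zeta\in\overline A$ and $G(\zeta)$ is close to $\mathbb T_0$, then $|G(\zeta)-v|\asymp|\zeta-c|^3$. Moreover $G$ is univalent on $B(\zeta,|\zeta-c|/C)$, with $|G'|\asymp|\zeta-c|^2$ there.
* **(G3)** Let $x\in\mathbb T_0$ and $d=|x-v|>0$. The branches of $G^{-1}$ taking $x$ to $g^{-1}(x)$ and to $\chi(x)$ are univalent on $B(x,d/C)$, with derivative $\asymp d^{-2/3}$. They give all preimages in $A$ of points of $A\cap B(x,d/C)$.

## 3. Approximation and real bounds

Fix $\theta,\nu\in\mathcal A$ with $\theta+\nu\ne1$. In the polynomial model, ignore $\nu$. Let $\theta_k=[a_1,\dots,a_k,1,1,\dots]$, and define $\nu_k$ likewise. Choose models $G_k$ for these numbers, with parameters in a compact set. After passing to a subsequence, they converge to a model $G_\infty$ for $\theta,\nu$.

The conjugacies $\xi_k$ converge uniformly, because they are monotone, each point of the critical orbit converges, and the limiting orbit is dense. Hence $\widetilde G_k\to\widetilde G_\infty$ uniformly.

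By the formula for $\Xi$, the derivatives $D\Xi_k$ converge locally uniformly off $\mathbb R$. As $|t|\to\infty$ they tend to $\operatorname{diag}(1,\frac12)$, uniformly in $k$. So the functions $K_k$ are uniformly bounded on compact subsets of the open caps, centers included.

**Conventions.** In §§3, 4 and 6, $G$ is any of the $G_k$, $k\le\infty$. The constants $C>0$ and $\lambda\in(0,1)$ may change from line to line. They and the constants in $\lesssim$ and $\asymp$ are independent of $k$ and of the level $n$. This is true of (G1)–(G3) by convergence.

Levels are at least a large fixed $n_0$. We write $b_n=b_n(\theta)$, so that $b_n(\theta_k)\le b_n$. We work at the bottom circle. In the two-circle model everything holds equally at the top circle, and the corresponding objects carry a prime.

Let $\ell$ be the invariant probability measure of $g$, lifted to $\mathbb R$. Let $\delta_n=|q_n\theta_k-p_n|$, where $p_n/q_n$ are the convergents of $\theta_k$, with $\theta_\infty=\theta$. Then
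$$\delta_n>3\delta_{n+3},\qquad\log(\delta_n/\delta_{n+1})\le b_{n+2}.$$
An *$n$-interval* is a closed interval $T\subset\mathbb R$ with $\ell(T)=\delta_n$.

We use the Herman–Świątek real bounds [EdF, Lemma 3.3 and Theorem 3.1]:

* **(R1)** Adjacent $n$-intervals have comparable lengths.
* **(R2)** An $n$-interval and an $(n+1)$-interval with endpoint $c$ have comparable lengths.

The constants come from the cross-ratio inequality and the power law at $c$, so they are uniform along our convergent sequence. Compare [Z2, §4].

An $(n+3)$-interval inside an $n$-interval has an adjacent $(n+3)$-interval that is also inside. By (R1), lengths therefore drop by a definite factor every three levels.

Next, tile $\mathbb R$ by $n$-intervals starting from a given one, $T$. By (R1), the tiles within distance $R|T|$ of $T$ have length at most $C_R|T|$. Together these observations give:

* **(R3)** An $(n+j)$-interval within distance $R|T|$ of an $n$-interval $T$ has length at most $C_R\lambda^j|T|$. In particular, $|T|\lesssim\lambda^n$.

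For $G_\infty$ only, we also use Yoccoz's almost-parabolic estimate [PZ, §6]. Let $\mathcal Q_n$ be the partition of the circle by the points $g^{-j}(c)$, $0\le j<q_n$. Suppose an atom $I$ of $\mathcal Q_n$ splits into consecutive atoms $I_1,\dots,I_m$ of $\mathcal Q_{n+1}$. Then $m\le a_{n+1}+1$ and
$$|I_j|\asymp |I|/\min(j,m+1-j)^2 .$$
Every $n$-interval contains an atom of $\mathcal Q_{n+4}$. Hence:

* **(R4)** Every $n$-interval $T$ satisfies $\log(1/|T|)\lesssim n\,b_{n+4}$.

## 4. First entries and area

Let $\omega(z,T)$ denote the harmonic measure of $T$ at $z$ in $S$. Define the decreasing sequences of sets
$$Z_n=\{z\in S:\omega(z,T)>\tfrac14\text{ for some $n$-interval }T\},\qquad X_n=\bigcup_{f\in\mathcal F}f(Z_n).$$
Thus $X_n$ is the set of points whose orbits meet $Z_n$.

Harmonic measure in $S$ is at most that in the upper half-plane, and the difference is at most $\operatorname{Im}z/h$. So for an $n$-interval $T$, a point $z\in S$, and a small constant $\varepsilon_0$:

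* **(H1)** If $\omega(z,T)>\frac14$, then $\operatorname{dist}(z,T)\le2\operatorname{Im}z\le4|T|$.
* **(H2)** If $\operatorname{dist}(z,T)\le\varepsilon_0|T|$, then $z\in Z_n$.

For (H2), note that by (R1) the interval $T$ and its two neighbors have total harmonic measure greater than $3/4$. Two further smallness conditions on $\varepsilon_0$ appear in §6.

For an $n$-interval $T$ with midpoint $x$, let $B_T=B(x-i|T|/2,|T|/4)$, a disk in $D_0$. Put
$$E_n=\bigcup_{f\in\mathcal F}\ \bigcup_{T\text{ an $n$-interval}}f(\chi(B_T)).$$
If $z\in B_T$, then $\operatorname{Re}z\in T$ and $|\operatorname{Im}z|\asymp|T|$. By (R3) and the disjointness of the sets $f(U)$,
$$\text{each point lies in at most $C$ of the sets }E_n.\tag{4.1}$$

**Lemma 4.1.** Let $\zeta\in A\setminus Z_n$. Suppose $G(\zeta)\in A$ and $\omega(G(\zeta),T)>\frac14$ for an $n$-interval $T$. Then there are $\rho>0$ and a disk $B\subset\chi(B_T)$ of radius $\asymp\rho$ such that:

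* $\operatorname{dist}(\zeta,B)\lesssim\rho$;
* both $\zeta$ and $B$ are at distance $\gtrsim\rho$ from $\partial A$;
* $G$ is univalent on $B(\zeta,\rho/C)$, with $|G'|\asymp|T|/\rho$ there.

*Proof.* Let $x$ be the midpoint of $T$. Put $d=|x-v|$ and $\rho=|T|(|T|+d)^{-2/3}$. On $B_T$ we have $|\chi'|\asymp\rho/|T|$. By Koebe's theorem, $\chi(B_T)$ contains a disk $B$ of radius $\asymp\rho$ whose double lies in $U$. By (H1), $|G(\zeta)-x|\le5|T|$. Let $L$ be a large constant.

*Case 1: $d\ge L|T|$.* The point $\zeta$ is the image of $G(\zeta)$ under one of the two branches in (G3).

Suppose it is the branch extending $g^{-1}$. Choose lifts so that $\varphi(G(\zeta))=\zeta$. Then $\varphi(T)$ is a real $n$-interval, and the maximum principle gives $\omega(\varphi(\cdot),\varphi(T))\ge\omega(\cdot,T)$ on $S$. Hence $\zeta\in Z_n$, a contradiction.

So it is the branch extending $\chi$. Both $\zeta$ and $B$ then lie within $C\rho$ of $\chi(x)$, with $C$ independent of $L$. By (G1) and (G2),
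$$\operatorname{dist}(\chi(x),\partial A)\asymp d^{1/3}\ge L\rho .$$
Fixing $L$ large gives the first two assertions.

*Case 2: $d<L|T|$.* Now $\rho\asymp|T|^{1/3}$. The point $\zeta$, the disk $B$ and the $n$-interval $g^{-1}(T)$ lie within $C\rho$ of $c$, and $|g^{-1}(T)|\asymp\rho$.

Suppose $\operatorname{Im}\zeta\le\eta\rho$. Since $|G'|\lesssim\rho^2$ on $B(c,C\rho)$, we have
$$|G(\zeta)-g(\operatorname{Re}\zeta)|\lesssim\eta|T|.$$
Thus $\operatorname{Im}G(\zeta)\lesssim\eta|T|$, and (H1) gives $\operatorname{dist}(g(\operatorname{Re}\zeta),T)\lesssim\eta|T|$. Since $g^{-1}$ is $\frac13$-Hölder,
$$\operatorname{dist}(\zeta,g^{-1}T)\lesssim\eta^{1/3}|g^{-1}T|.$$
For a small constant $\eta$, (H2) now gives $\zeta\in Z_n$, a contradiction. So $\operatorname{Im}\zeta\gtrsim\rho$, and the first two assertions hold.

In both cases $|\zeta-c|\asymp(|T|+d)^{1/3}\ge\rho$. The last assertion follows from (G2). ∎

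**Lemma 4.2.** Let $x\in X_n\setminus Z_n$, and let $z=G^j(x)$ be its first iterate in $Z_n$. Let $T$ be an $n$-interval with $\omega(z,T)>\frac14$. There is a radius $r=r_n(x)\lesssim\operatorname{dist}(x,\partial S)$ such that:

1. $B(x,Cr)\cap E_n$ contains a disk of radius $r/C$.
2. $G^j$ maps $B(x,2r)$ univalently into $B(z,\varepsilon_0|T|/4)$, with derivative $\asymp|T|/r$. The earlier iterates map $B(x,2r)$ into $A$.

*Proof.* Apply Lemma 4.1 to $\zeta=G^{j-1}(x)$, and write $x=f(\zeta)$ with $f\in\mathcal F$. The convex hull of $\{\zeta\}\cup B$ has diameter $\lesssim\rho$ and distance $\gtrsim\rho$ from $\partial S$. Since $f$ is univalent on $S$, it has bounded distortion there.

Take $r=\epsilon\rho|f'(\zeta)|$ with a small constant $\epsilon$. Both assertions follow from Koebe's theorem, and the bound on $r$ follows from the Schwarz lemma. ∎

The next lemma is the duality argument of Fefferman and Stein [FS].

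**Lemma 4.3.** Let $H_l$ be measurable subsets of a disk $B^*$, with overlap at most $C_0$. Let $Y_l$ be measurable sets such that every point of $Y_l$ is the center of a disk in which $H_l$ has density at least $1/C_0$. Put $N=\sum_l1_{Y_l}$. Then
$$\operatorname{area}\{N\ge t\}\le C\lambda^t\operatorname{area}B^*\qquad(t\ge1),$$
where $C$ and $\lambda<1$ depend only on $C_0$.

*Proof.* Let $p\ge2$, let $p^*$ be its conjugate exponent, and let $u\ge0$ satisfy $\|u\|_{p^*}=1$. Let $\mathcal M$ be the uncentered maximal operator. The Vitali covering lemma gives $\int_{Y_l}u\lesssim\int_{H_l}\mathcal Mu$. Since $\|\mathcal Mu\|_{p^*}\lesssim p$,
$$\int Nu\lesssim\int_{B^*}\mathcal Mu\lesssim p\,(\operatorname{area}B^*)^{1/p}.$$
Thus $\|N\|_p\le C_1p\,(\operatorname{area}B^*)^{1/p}$. Apply Chebyshev's inequality with $p=\max(2,t/(eC_1))$. ∎

Write $\Omega_R(T)=\{z\in S:\operatorname{dist}(z,T)\le R|T|\}$.

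**Proposition 4.4.** In $A$ we have $\operatorname{area}X_m\lesssim\lambda^m$. Moreover, for fixed $R$, all large $n$, and every $n$-interval $T$,
$$\operatorname{area}(X_m\cap\Omega_R(T))\lesssim\lambda^{m-n}|T|^2\qquad(m\ge n),$$
$$\operatorname{area}(X'_m\cap\Omega_R(T))\lesssim\lambda^m|T|^2\qquad(m\ge n_0).$$

*Proof.* Put $t=\lfloor(m-n)/2\rfloor$. By (H1) and (R3), the set $Z_{n+t}\cap\Omega_R(T)$ has area $\lesssim\lambda^t|T|^2$.

Every other point of $X_m\cap\Omega_R(T)$ lies in
$$Y_l=(X_l\setminus Z_l)\cap\Omega_R(T)\qquad\text{for all }n+t\le l\le m .$$
For points of $Y_l$, the radii in Lemma 4.2 are $\lesssim|T|$. By Lemma 4.2(1) and (4.1), Lemma 4.3 applies with a disk $B^*$ of radius $\asymp|T|$ and $H_l=E_l\cap B^*$. This proves the first local estimate.

The global estimate is proved in the same way, with $n=n_0$ and a fundamental rectangle of $S$ in place of $\Omega_R(T)$.

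For large $n$, the set $\Omega_R(T)$ is disjoint from $Z'_{n_0}$. So every point of $X'_m\cap\Omega_R(T)$ lies in $X'_l\setminus Z'_l$ for all $n_0\le l\le m$. Lemma 4.3 gives the last estimate. ∎

## 5. Shrinking

In this section $G=G_\infty$.

**Proposition 5.1.** For every $R>0$,
$$\sup\{\operatorname{diam}\varphi^n(E):E\subset\overline S,\ \operatorname{diam}E\le R\}\longrightarrow0\qquad(n\to\infty).$$

*Proof.* We first show that $\mathcal F$ is uniformly equicontinuous on $\overline S$. Away from $\partial S$ this follows from the Schwarz lemma.

Let $y_n$ be $\varepsilon_0/2$ times the minimal length of an $n$-interval. If $0<\operatorname{Im}z\le y_n$, then $B(z,\frac12\operatorname{Im}z)\subset Z_n$ by (H2). For $f\in\mathcal F$, the map $\pi f$ sends this disk injectively into $X_n$. Proposition 4.4 and the mean value inequality give
$$|f'(z)|\operatorname{Im}z\lesssim\lambda^{n/2}.$$
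By (R4),
$$\int_0^{y_n}|f'(x+iy)|\,dy\lesssim\sum_{m\ge n}\lambda^{m/2}\log\frac{y_m}{y_{m+1}}\lesssim\sum_{m\ge n}\lambda^{m/2}\,m\,b_{m+5}.$$
This tends to $0$ because $b_m=e^{o(m)}$. So equicontinuity holds up to $L_0$.

In the two-circle model the same argument applies at $L_1$. In the polynomial model $\varphi(L_1)$ has positive distance from $\partial S$, so the interior estimate suffices there.

Now take a compact rectangle $Q\subset\overline S$ of full height, containing $\overline U$, with width greater than $R+1$. Take any sequence $\varphi^{n}(\cdot+j_n)$ with $n\to\infty$. After subtracting integers, a subsequence converges uniformly on $Q$.

The sets $\widetilde G^{-n}(U)$ are disjoint subsets of $A$, so the areas of $\varphi^n(U+j_n)$ tend to zero. The limit is therefore constant on $U$, and hence on $Q$. ∎

Put $\Lambda=\bigcap_n\widetilde G^{-n}(\overline A)=\bigcap_n\pi\varphi^n(\overline S)$.

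**Corollary 5.2.** The set $\Lambda$ is a continuous image of a circle. For both $i=0$ and $i=1$, every point of $\Lambda$ is a limit of points whose orbits enter $D_i$.

*Proof.* By (2.3) and Proposition 5.1, the loops $t\mapsto\pi\varphi^n(2^nt)$ converge uniformly to a loop with image $\Lambda$. By the same proposition, every point of $\Lambda$ is within $o(1)$ of $\pi\varphi^n(L_i)=\partial\widetilde G^{-n}(D_i)$. ∎

## 6. Mean dilatation

The estimates in this section are uniform in $k$.

**Lemma 6.1.** If $T$ is an $n$-interval and $V=\{z\in D_0:\operatorname{dist}(z,T)\le\varepsilon_0|T|\}$, then
$$\int_VK\lesssim b_{3n}|T|^2 .$$

*Proof.* By change of variables, $\int_VK=\int_{\Xi^{-1}V}|D\Xi|^2$.

Let $\Xi(s-it)\in V$ with $t>0$. The number $\xi(s)$ lies between $u_-$ and $u_+$, and
$$\xi(s+t/2)-\xi(s-t/2)\le2|u_+-u_-|\le4\varepsilon_0|T|.$$
So $\xi([s-t/2,s+t/2])$ lies within $6\varepsilon_0|T|$ of $T$. For small $\varepsilon_0$, (R1) places it in the union of $T$ and its two neighbors.

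It follows that $t\le3\delta_n$, and that $\xi([s-t,s+t])$ lies in the union $T^*$ of seven consecutive $n$-intervals centered at $T$. By (R1), $|T^*|\asymp|T|$.

Fix $t$, and put $\Delta(s)=\xi(s+t)-\xi(s-t)$ for those $s$ with $\xi([s-t,s+t])\subset T^*$. By Fubini's theorem,
$$\int\Delta\,ds\le2t|T^*|.$$
Also $\sup\Delta\le|T^*|$, and (R3) gives $\sup\Delta\lesssim\lambda^j|T|$ when $t\le\delta_{n+j}$. Bounding $\int\Delta^2$ by $\sup\Delta\cdot\int\Delta$ and using (2.1), we get
$$\int_VK\lesssim|T|^2\Big(1+\sum_{j\ge0}\lambda^j\log\frac{\delta_{n+j}}{\delta_{n+j+1}}\Big)\lesssim|T|^2\sum_{j\ge0}\lambda^jb_{n+j+2}.$$
The terms with $j\le n$ sum to $O(b_{3n})$. The others sum to at most $\sum_j\lambda^jb_{2j+2}<\infty$. ∎

For an interval $T$, put
$$\Omega(T)=\Omega_6(T)\cup\{z:\operatorname{dist}(z,T)\le\varepsilon_0|T|\}.$$

**Proposition 6.2.** The integral of $K$ over $\Sigma$ with respect to spherical area is bounded. For all large $n$ and every $n$-interval $T$,
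$$\int_{\Omega(T)}K\lesssim b_{6n}|T|^2 .$$

*Proof.* The integral over each cap is bounded, by Lemma 6.1 at level $n_0$ and the bound for $K$ on compact subsets of the cap.

Let $I_m$ be the $m$-interval with left endpoint $c$. By (R2), choose $C_2\ge2$ with $|I_m|\le C_2|I_{m+1}|$. Define
$$W_m=\{z\in U:\varepsilon_0|I_m|/C_2<|z-c|\le\varepsilon_0|I_m|\}\qquad(m>n_0).$$
Define $W_{n_0}$ in the same way, but without the upper bound.

These sets cover $U$, with bounded overlap by (R3). They have bounded hyperbolic diameter in $S$ by (G1). For $m>n_0$ we have $\operatorname{area}W_m\asymp|I_m|^2$, and $W_m\subset Z_m$ by (H2).

For $m>n_0$, the set $G(W_m)\subset D_0$ lies within $C\varepsilon_0^3|g(I_m)|$ of $v$. We choose $\varepsilon_0$ so that $C\varepsilon_0^3\le\varepsilon_0$. On $W_m$ the map $G$ is injective, with $|G'|\asymp|g(I_m)|/|I_m|$. Lemma 6.1 for the interval $g(I_m)$ gives
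$$\int_{W_m}K\lesssim b_{3m}\operatorname{area}W_m .$$
For $m=n_0$ this follows from the bound on the cap. Since $K\circ f=K$ on $U$, Koebe's theorem yields
$$\int_{f(W_m)}K\lesssim b_{3m}\operatorname{area}f(W_m)\qquad(f\in\mathcal F).\tag{6.1}$$

For fixed $m>n_0$, the pieces $f(W_m)$ are disjoint and lie in $X_m$. On the part of $S$ outside all the pieces $f(W_m)$ and $f(W'_m)$, we have $K=1$. So Proposition 4.4 gives
$$\int_AK\lesssim1+\sum_m(b_{3m}+b'_{3m})\lambda^m<\infty .$$

For the local estimate, note that all pieces have bounded hyperbolic diameter in $S$, by the Schwarz lemma. Those meeting $\Omega_6(T)$ therefore lie in $\Omega_R(T)$ for a fixed $R$. We sum (6.1) over them in three groups.

* The pieces $f(W_m)$ with $m\le2n$ contribute $\lesssim b_{6n}|T|^2$, by bounded overlap.
* The pieces $f(W_m)$ with $m>2n$ contribute $\lesssim|T|^2\sum_mb_{3m}\lambda^{m/2}\lesssim|T|^2$, by Proposition 4.4.
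* The pieces $f(W'_m)$ contribute $\lesssim|T|^2\big(1+\sum_mb'_{3m}\lambda^m\big)\lesssim|T|^2$, by the same proposition.

Lemma 6.1 bounds the part of $\Omega(T)$ in the cap. ∎

## 7. Straightening the models

Write $G=G_\infty$. Let $F=F_{\theta,\nu}$ in the two-circle model and $F=P_\theta$ in the polynomial model.

**Theorem 7.1.** There is an orientation-preserving homeomorphism $\psi:\Sigma\to\widehat{\mathbb C}$ with $\psi\widetilde G=F\psi$, such that $\psi\circ\Xi$ is conformal on each rotation cap.

*Proof.* **Bounded type surgery.** For finite $k$, the maps $\Xi_k$ are quasiconformal. Give each rotation cap the conformal structure in which $\Xi_k^{-1}$ is conformal. Pull it back by $\widetilde G_k$, and use the standard structure elsewhere. The resulting structure is invariant and has bounded dilatation $K_k$.

The measurable Riemann mapping theorem gives a quasiconformal map $\psi_k$ conjugating $\widetilde G_k$ to a quadratic rational map $F_k$. The cap centers become fixed points. Their multipliers are $e^{2\pi i\theta_k}$ and either $e^{2\pi i\nu_k}$ or $0$.

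Sending these points to $0$ and $\infty$ and rescaling, we get $F_k=F_{\theta_k,\nu_k}$ or $F_k=P_{\theta_k}$. So $F_k\to F$. The limit has degree two; in the two-circle model this uses $\theta+\nu\ne1$.

**Three marked points.** Mark the critical point $c_0$ of $G_k$ and its first two iterates. They converge to three distinct points.

Along a subsequence, their $\psi_k$-images converge to $e,F(e),F^2(e)$, where $e\ne0,\infty$ is a critical point of $F$. By the Fatou–Shishikura inequality, $F$ has at most two nonrepelling cycles, so $e$ is not periodic. Also, $e$ is the only preimage of $F(e)$. Hence these three limits are distinct too.

**Equicontinuity of $\psi_k^{-1}$.** The spherical Dirichlet energy of $\psi_k^{-1}$ is at most a constant times $\int_\Sigma K_k$. This is bounded by Proposition 6.2.

By the Courant–Lebesgue lemma, about every point there is a circle of radius in $(\epsilon,\sqrt\epsilon)$ whose image has length $O(|\log\epsilon|^{-1/2})$. Two of the marked points lie outside this circle. So it is the inside that has a small image.

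**A criterion for equicontinuity of $\psi_k$ at a point $x$.** Suppose there are radii $r_n\to0$, with boundedly many in each interval $[r,2r]$, and numbers $w_n>0$ such that
$$\limsup_{k\to\infty}\int_{B(x,r_n)}K_k\le w_nr_n^2,\qquad\sum_n\frac1{w_n}=\infty.\tag{7.1}$$
Let $u_n$ equal $1$ on $B(x,r_n/2)$ and $0$ outside $B(x,r_n)$, with $|\nabla u_n|\le2/r_n$. For a finite set $I$ of large indices, put
$$\sigma=\sum_{n\in I}\frac1{w_n},\qquad u=\frac1\sigma\sum_{n\in I}\frac{u_n}{w_n}.$$
The supports of the gradients have bounded overlap. So for large $k$, the Dirichlet energy of $u\circ\psi_k^{-1}$ is at most
$$\int K_k|\nabla u|^2\lesssim1/\sigma .$$
Thus $\psi_k$ maps a small round annulus about $x$ to an annulus of modulus $\gtrsim\sigma$, which can be made arbitrarily large. The outer complementary disk contains two marked points. Hence the inner one has a small image, and $(\psi_k)$ is equicontinuous at $x$.

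**Equicontinuity of $\psi_k$ everywhere.** There are five cases.

(a) *$x$ lies in an open cap.* The $K_k$ are uniformly bounded near $x$, so (7.1) holds in a local coordinate.

(b) *$x$ lies on an invariant circle, say $\mathbb T_0$.* Let $T_n$ be the $n$-interval of $G$ with left endpoint $x$, and put $r_n=\varepsilon_0|T_n|/2$. By (R3), boundedly many of these radii lie in each interval $[r,2r]$.

Each $T_n$ is a limit of $n$-intervals of the $G_k$. So Proposition 6.2 gives (7.1) with $w_n=Cb_{6n}$. Here $\sum1/b_{6n}=\infty$, because $(b_n)$ is nondecreasing and $\sum1/b_n=\infty$.

(c) *Some iterate $y=\widetilde G^j(x)$ is of type (a) or (b).* For a small disk $V$ about $x$ and large $k$, the set $F_k^j\psi_k(V)=\psi_k\widetilde G_k^j(V)$ is small, by equicontinuity at $y$. Since $F_k^j\to F^j$ and $F^j$ has finite fibers, the connected set $\psi_k(V)$ is small.

(d) *The orbit of $x$ stays in a compact subset of $A$.* Write $x=f_j(\zeta_j)$, where $f_j\in\mathcal F$ and $\zeta_j$ is a lift of $G^j(x)$. Put $r_j=\epsilon|f_j'(\zeta_j)|$ for a small fixed $\epsilon$. By Proposition 5.1, $r_j\to0$.

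By Koebe's theorem, $G^j$ maps $B(x,2r_j)$ univalently into $A$, with derivative $\asymp1/r_j$. The same holds for $G_k^j$ on $B(x,r_j)$ when $k$ is large. The bound on $\int_A K_k$ now gives (7.1) along a sparse subsequence, with $w_j$ constant.

(e) *The orbit of $x$ stays in $A$ and accumulates on $\partial A$.* It then accumulates on an invariant circle, say $\mathbb T_0$. By (H1) and (H2), $x\in X_n\setminus Z_n$ for all large $n$.

Take $r_n=r_n(x)$ from Lemma 4.2. By Lemma 4.2(1), (4.1) and a comparison of areas, boundedly many $r_n$ lie in each interval $[r,2r]$. In particular $r_n\to0$.

Fix $n$, and let $j,z,T$ be as in that lemma. Choose $n$-intervals $T^{(k)}$ of $G_k$ converging to $T$. For large $k$,
$$B(z,\varepsilon_0|T|/4)\subset\Omega(T^{(k)}).$$
Indeed, by (H1) this disk lies within $5|T|$ of $T$, and if it meets $\mathbb R$ it lies within $\frac34\varepsilon_0|T|$ of $T$.

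For large $k$, the map $G_k^j$ sends $B(x,r_n)$ univalently into this disk, with derivative $\asymp|T|/r_n$. Also $K_k=K_k\circ G_k^j$ on $B(x,r_n)$. Proposition 6.2 gives (7.1) with $w_n=Cb_{6n}$.

**The limit.** By Arzelà–Ascoli, a subsequence of $(\psi_k)$ converges uniformly, together with the inverses, to a homeomorphism $\psi$. The conjugacy equation and the conformality on the caps pass to the limit. ∎

**Proof of Theorem A.** The sets $\psi(\overline D_0)$ and $\psi(\overline D_1)$ are disjoint and forward invariant. So the complement of $\psi(\Lambda)$ lies in the Fatou set. By Corollary 5.2, the iterates of $F$ are not equicontinuous at any point of $\psi(\Lambda)$.

Hence $J(F)=\psi(\Lambda)$. This is a continuous image of a circle, so it is locally connected.

On the image of a rotation cap, $F$ is conformally conjugate to an irrational rotation. The boundary of this image is a Jordan curve in $J(F)$ through a critical point, so the image is the whole Siegel disk. The polynomial model gives Theorem A. ∎

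The two-circle model gives the assertions of Theorem B about the Julia set and the Siegel disks. The polynomial model also shows that the interior of the filled Julia set of $P_\theta$ is the union of the iterated preimages of its Siegel disk.

## 8. The mating

From now on $G$ is the limiting two-circle model.

Compactify the dynamical planes of $P_\theta$ and $P_\nu$ by circles at infinity, and glue these circles by $t\sim-t$. We obtain a sphere with a degree two branched covering $\Theta$, the *formal mating*. It acts on the equator by angle doubling.

Let $R_t$ be the closed arc formed by the ray of angle $t$ of $P_\theta$ and the ray of angle $-t$ of $P_\nu$. By Theorem A and Carathéodory's theorem, these arcs form a continuous family. They cover the complement of the interiors of the filled Julia sets.

Two points are *ray equivalent* if they are equal or are joined by a finite chain of these arcs. On the filled Julia sets this is the gluing relation of §1.

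The closed Siegel disks are disjoint Jordan disks. By the Schoenflies theorem, we may identify the sphere with $\Sigma$, preserving orientation, so that:

* the Siegel disks become $D_0,D_1$ and the critical points become $c_0,c_1$;
* $\Theta=\widetilde G$ on $\overline D_0\cup\overline D_1$;
* $\psi$ is conformal on the caps with respect to the polynomial coordinates.

The construction of §2.4 is topological, so it also gives a map $\varphi_\Theta:\overline S\to\overline S$. This map is injective on $S$ and satisfies (2.2) and (2.3) for $\Theta$.

### Step 1. A sequence of homeomorphisms

The lifts of $g_i(c_i)$ cut $L_i$ into unit intervals. By (2.2), $\pi\varphi_\Theta=g_i^{-1}\pi$ on every second one. Let $\mathcal I_i$ be the union of these closed intervals. Then $\varphi_\Theta(\mathcal I_i)=L_i$.

Choose an integer $j_i$ such that $\mathcal I_i+j_i$ is the corresponding set for $\varphi$. On $\mathcal I_i$, the function
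$$\varphi(w+j_i)-\varphi_\Theta(w)-j_i$$
is continuous, integer valued and 2-periodic, so it is constant. Increasing $j_i$ by 2 decreases this constant by 1. We can therefore arrange that
$$\varphi(w+j_i)=\varphi_\Theta(w)+j_i\qquad(w\in\mathcal I_i).\tag{8.1}$$

We construct homeomorphisms $\Phi_n$ of $\Sigma$, equal to the identity on the closed caps, and lifts $\widehat\Phi_n:\overline S\to\overline S$, such that
$$\widehat\Phi_n(w)=w+j_i\ \text{ on }L_i,\qquad\widetilde G\Phi_{n+1}=\Phi_n\Theta,\qquad\widehat\Phi_{n+1}\varphi_\Theta=\varphi\widehat\Phi_n.\tag{8.2}$$
Start with $\widehat\Phi_0(w)=w+j_0+(j_1-j_0)\operatorname{Im}w/h$.

Suppose $\Phi_n$ is constructed. It fixes both critical values, so there are two homeomorphisms $\Phi_{n+1}$ with $\widetilde G\Phi_{n+1}=\Phi_n\Theta$. They differ by $\iota$. One of them satisfies $\Phi_{n+1}\pi\varphi_\Theta=\pi\varphi\widehat\Phi_n$.

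By (8.1), this one is the identity on each $\mathbb T_i$. By uniqueness of lifts it is the identity on each cap. Choose $\widehat\Phi_{n+1}$ to satisfy the last equation of (8.2). The first equation then follows from (8.1).

### Step 2. Convergence

For $m\ge n$,
$$\widehat\Phi_m\varphi_\Theta^n=\varphi^n\widehat\Phi_{m-n}.\tag{8.3}$$
Applying this on $\partial S$ shows that $\Phi_m=\Phi_n$ on $\Theta^{-n}(\partial A)$.

By induction on $n$, the equality also holds on $\Theta^{-n}(D_0\cup D_1)$. Indeed, on each component the two maps are lifts of the same map, and they agree on its boundary.

Let $d_n=\sup|\widehat\Phi_n(w)-w|$. By (8.2) and (2.3), the displacement of $\widehat\Phi_{n+1}$ on $\varphi_\Theta(\overline S)$ is at most $d_n/2+C$.

The rest of $\overline S$ consists of the lifts of the two disks $\Theta^{-1}(D_i)\setminus D_i$. There $\Phi_{n+1}=\Phi_1$. The closure of each lifted disk meets $\partial S$, so also $\widehat\Phi_{n+1}=\widehat\Phi_1$ there. Thus
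$$d_{n+1}\le\max(d_1,\ d_n/2+C),$$
and the sequence $(d_n)$ is bounded.

By (8.3) and Proposition 5.1, the maps $\widehat\Phi_m$ with $m\ge n$ differ by $o(1)$ on $\varphi_\Theta^n(\overline S)$ as $n\to\infty$. They agree elsewhere. So $\widehat\Phi_n\to\widehat\Phi$ and $\Phi_n\to\Phi$ uniformly. The limit $\Phi$ is surjective, and
$$\Phi\Theta=\widetilde G\Phi,\qquad\widehat\Phi\varphi_\Theta=\varphi\widehat\Phi,\qquad\sup|\widehat\Phi(w)-w|<\infty.\tag{8.4}$$

The map $\Phi$ sends $\Theta^{-n}(D_i)$ homeomorphically onto $\widetilde G^{-n}(D_i)$. There $\psi\Phi$ is conformal in the polynomial coordinates, since $F^n\psi\Phi=\psi\Theta^n$. The remaining set $\bigcup_tR_t$ is mapped into $\Lambda$.

### Step 3. The fibers of $\Phi$ are the ray classes

Fibers over points outside $\Lambda$ are single points. For the other fibers we prove three facts.

*$\Phi$ is constant on each $R_t$.* The lifts of these arcs to $\overline S$ have uniformly bounded diameter. Each lift of $R_t$ is the $\varphi_\Theta^n$-image of a lift of $R_{2^nt}$. By (8.4), its $\widehat\Phi$-image is, for every $n$, the $\varphi^n$-image of a set of bounded diameter. By Proposition 5.1 it is a point.

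*A fiber contains at most two of the arcs $R_t$.* Suppose $\varphi(w_1)=\varphi(w_2)$ with $w_1\ne w_2$. By (2.2), $w_1-w_2$ is an odd integer, and $\pi\varphi(w_1)$ is fixed by $\iota$, hence critical. So $\varphi$ is at most two-to-one, and it is one-to-one over noncritical points. An orbit of $\widetilde G$ meets $\{c_0,c_1\}$ at most once. Therefore every $\varphi^n$ is at most two-to-one on $\overline S$.

Suppose three points of the equator had the same $\Phi$-image. Choose lifts $e_1,e_2,e_3$ with the same $\widehat\Phi$-image. On the lifted equator, $\varphi_\Theta^{-1}$ is a lift of angle doubling, so the points $\varphi_\Theta^{-n}(e_j)$ move arbitrarily far apart. By (8.4), their $\widehat\Phi$-images are distinct for large $n$ and have the same image under $\varphi^n$. This is a contradiction.

*Fibers are connected.* Let $\epsilon_n$ be the uniform spherical distance from $\Phi_n$ to $\Phi$. Then
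$$\Phi^{-1}(y)\subset\Phi_n^{-1}\big(\overline B(y,\epsilon_n)\big)\subset\Phi^{-1}\big(\overline B(y,2\epsilon_n)\big).$$
So $\Phi^{-1}(y)$ is a Hausdorff limit of continua.

A fiber over a point of $\Lambda$ is therefore either one arc $R_t$ or two intersecting arcs. Since $\Phi$ is constant on ray classes, each fiber is exactly one ray class.

### Conclusion

Restrict $\psi\Phi$ to the disjoint union of the two filled Julia sets. This restriction is a continuous surjection onto $\widehat{\mathbb C}$, and its fibers are the classes of the gluing relation.

By compactness it induces a homeomorphism from the glued space to $\widehat{\mathbb C}$. This homeomorphism conjugates the glued dynamics to $F_{\theta,\nu}$ and is conformal on the interiors. So $F_{\theta,\nu}$ is a conformal mating.

Any conformal mating is a quadratic rational map with two distinct fixed points of multipliers $e^{2\pi i\theta}$ and $e^{2\pi i\nu}$. Moving them to $0$ and $\infty$ and rescaling gives $F_{\theta,\nu}$. This proves Theorem B. ∎
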